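\documentclass[12pt]{amsart}

\usepackage{amssymb}

\newcommand{\eps}{\varepsilon}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\K}{{\mathbb K}}
\DeclareMathOperator*{\Lim}{Lim}
\DeclareMathOperator{\re}{Re}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Denjoy's theorem for arbitrary paths]{Denjoy's theorem on asymptotic functions for arbitrary paths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Denjoy proved in 1907 that an entire function of order $\rho$ has at most $2\rho$ asymptotic functions of order less than $1/(2+1/\rho)$, provided that the asymptotic paths are rays. For arbitrary paths this bound has been known only up to order $1/4$. We remove the restriction on the paths. More generally, we show that if there are at least two asymptotic functions of order less than $1/2$, then their orders $\sigma_0\le\sigma_1\le\cdots$ satisfy
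\[
\frac1\rho+\sum_{j\ge1}\min\Big\{\frac1\rho,\frac1{\sigma_j}-2\Big\}\le2,
\]
and that this is the only restriction on these orders.

The proof shows that between asymptotic paths there must be either growth or winding. The winding is measured by a new version of Carleman's inequality for systems of entire functions, which allows the paths to cross one another infinitely often.
\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be an entire function, with maximum modulus $M(r,f)$ and order
\[
\rho=\limsup_{r\to\infty}\frac{\log\log M(r,f)}{\log r}.
\]
An entire function $a$ is an \emph{asymptotic function} of $f$ if $f(z)-a(z)\to0$ as $z\to\infty$ along some path. By the Denjoy--Carleman--Ahlfors theorem, $f$ has at most $2\rho$ constant asymptotic functions; see \cite[Chapter~8]{Hay}. In general it is natural to consider asymptotic functions of order less than $1/2$, since by Wiman's theorem two of these cannot share a path.

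Denjoy~\cite{Den} proved that $f$ has at most $2\rho$ asymptotic functions of order less than $1/(2+1/\rho)$, if the paths are rays. Ahlfors removed the restriction to rays for constants, but Denjoy's theorem itself has not been extended to arbitrary paths. The problem of counting asymptotic functions appears in Hayman's collection \cite[Problem~2.3]{HL}.

For arbitrary paths, Somorjai obtained the bound $2\rho$ for orders less than $1/30$ (see \cite[Update~2.3]{HL}) and Fenton~\cite{Fen} obtained it for orders less than $1/4$. Hayman \cite[p.~577]{Hay} extended this to order $1/4$, minimal type. Note that $1/4$ is the value of Denjoy's exponent at $\rho=1/2$, whereas this exponent tends to $1/2$ as $\rho\to\infty$. Later results of Hinkkanen and Rossi~\cite{HR}, of Dudley Ward and Fenton, and of Hinkkanen, Miles and Rossi~\cite{HMR} require extra hypotheses on $f$ or on the paths; a survey is given in~\cite{HMR}. Without such hypotheses, it appears to have been unknown whether the number of asymptotic functions of order at most $\sigma$ is always finite when $1/4<\sigma<1/2$.

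Our main result applies to all orders less than $1/2$ and to all paths. We use the convention $1/0=\infty$.

\begin{theorem}\label{main}
Let $f$ be an entire function of finite order $\rho$ with at least two asymptotic functions of order less than $1/2$. Then these asymptotic functions can be listed in a finite or infinite sequence with orders $\sigma_0\le\sigma_1\le\cdots$, and
\begin{equation}\label{relation}
\frac1\rho+\sum_{j\ge1}\min\Big\{\frac1\rho,\frac1{\sigma_j}-2\Big\}\le2.
\end{equation}
\end{theorem}

If all the orders are at most $\sigma$, then each term of the sum is at least $\min\{1/\rho,1/\sigma-2\}$. This gives the following.

\begin{corollary}\label{count}
Let $f$ be an entire function of order $\rho\in[1/2,\infty)$ and let $0\le\sigma<1/2$. Then $f$ has at most
\[
\max\Big\{2\rho,\;1+\Big(2-\frac1\rho\Big)\frac{\sigma}{1-2\sigma}\Big\}
\]
asymptotic functions of order at most $\sigma$. In particular, it has at most $2\rho$ of order at most $1/(2+1/\rho)$, so Denjoy's theorem holds for arbitrary paths.
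\end{corollary}

The inequality \eqref{relation} cannot be improved for any values of the parameters.

\begin{theorem}\label{sharp}
Let $1/2<\rho<\infty$ and let $\sigma_0\le\sigma_1\le\cdots$ be a finite or infinite sequence in $[0,1/2)$ that satisfies \eqref{relation}. Then some entire function of order $\rho$ has distinct asymptotic functions of orders $\sigma_0,\sigma_1,\ldots$, along rays.
\end{theorem}

Our strategy has a parallel in the work of Nicks, Rippon and Stallard~\cite{NRS} on Baker's conjecture. They show that the image of a long curve must either stretch or wind round the origin. They measure the winding by a length--area argument in logarithmic coordinates, and obtain the necessary growth from an estimate of Beurling. We also use Beurling's estimate, and prove a similar alternative for the regions between asymptotic paths. Either $f$ grows rapidly in such a region, or the difference of two asymptotic functions can be continued approximately across it, to a domain that winds more than once round the origin. The two cases give the two terms of the minimum in \eqref{relation}.

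The main difficulty is that, unlike the paths for distinct constants, our paths need not be disjoint. They may meet wherever the difference of two asymptotic functions is small, so their cyclic order may change infinitely often. An estimate for each pair of paths then loses too much, and all the paths have to be treated together.

The theorem of Fenton also gives information about the type of $f$, which our method does not. This suggests the following.

\smallskip
{\bf Question}\; If $f$ has $n\ge2$ asymptotic functions of order less than $1/(2+2/n)$, must the growth of $f$ be at least order $n/2$, mean type?

\smallskip
\noindent{\it Remarks}\\
1. By Theorem~\ref{sharp}, the integer part of the bound in Corollary~\ref{count} is attained whenever $\rho>1/2$. This determines for which $\rho$ and $\sigma$ the bound $2\rho$ proposed in \cite[Problem~2.3]{HL} is valid. For each $\rho>1/2$ it fails when $\sigma$ is close to $1/2$.

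2. Theorem~\ref{main} implies that $\sum_j(1/2-\sigma_j)<\infty$. By Theorem~\ref{sharp}, this sum can have infinitely many terms.

3. Several ideas are borrowed. The energy estimate in Section~7 extends that of Carleman~\cite{Car}, and the weights used there are modelled on Harder--Narasimhan filtrations. Limits of normalised logarithms are used as by Eremenko and Sodin~\cite{ES}, and limits of norms over a non-archimedean field as by Parreau~\cite{Par}. Theorem~\ref{system} below is analogous to the generalised Singleton bound of coding theory~\cite{ST}, and the counting in Lemma~\ref{wirt} was suggested by a partition argument of Chen and Zhang~\cite{CZ}.

\smallskip
The paper is organised as follows. Section~2 states the two results on which Theorem~\ref{main} rests, Theorems~\ref{wind} and~\ref{system}, and Section~3 deduces Theorem~\ref{main} from them. Section~4 collects some growth estimates, and Theorem~\ref{wind} is proved in Section~5. Section~6 contains two lemmas on filtrations of vector spaces, which are used in Section~7 to prove Theorem~\ref{system}. Theorem~\ref{sharp} is proved in Section~8.

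\section{Winding and systems of entire functions}

For a measurable set $E\subset\C$, let $\theta(r,E)$ be the measure of $\{y\in[0,2\pi):re^{iy}\in E\}$. For a bounded measurable function $\omega$ on $[1,\infty)$, put
\[
\langle\omega\rangle=\liminf_{R\to\infty}\frac1{\log R}\int_1^R\omega(r)\,\frac{dr}r,
\]
and write $\langle E\rangle$ for $\langle\theta(\cdot,E)\rangle$. A function is \emph{polynomially bounded} on a set if its modulus there is at most $C(1+|z|)^K$, for some $C$ and $K$.

Our first result is the alternative between growth and winding. The function $f$ grows in the sets $\Omega_m$, and the winding takes place over the sets $Z_m$. A cube root is taken to make room for the extra winding.

\begin{theorem}\label{wind}
Let $f$ be an entire function of finite order $\rho$ with distinct asymptotic functions $a_0,\dots,a_n$, $n\ge1$, of orders $\sigma_0,\dots,\sigma_n<1/2$. Then, for some $k\ge1$, there are open sets $\Omega_1,\dots,\Omega_k,Z_1,\dots,Z_k$, which are pairwise disjoint outside a bounded set and satisfy
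\[
\langle\Omega_m\rangle\ge\pi/\rho,\quad\text{for }1\le m\le k,
\]
and there is a division of $\{0,\dots,n\}$ into groups $\mathcal G_1,\dots,\mathcal G_k$, some possibly empty, with the following property. For each non-empty group $\mathcal G=\mathcal G_m$ there are entire functions $g_j$ and domains $S_j$, $j\in\mathcal G$, such that
\begin{itemize}
\item[(a)] $g_j$ is polynomially bounded outside $S_j$;
\item[(b)] for $i\ne j$, the function $g_i-g_j$ is transcendental and has order at most $3\max\{\sigma_i,\sigma_j\}$;
\item[(c)] for $r>0$, we have $\theta(r,S_j)=2\pi/3$,
\[
\theta\Big(r,\bigcup_{j\in\mathcal G}S_j\Big)\le\frac{4\pi}3\quad\text{and}\quad
\theta\Big(r,\bigcap_{j\in\mathcal G}S_j\Big)=\frac{2\pi-\theta(r^3,Z_m)}3.
\]
\end{itemize}
\end{theorem}

Our second result may be of independent interest. It says that if entire functions have differences of small order, then the sets on which they are large must be correspondingly wide in total.

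\begin{theorem}\label{system}
Let $g_0,\dots,g_n$ be entire functions and let $S_0,\dots,S_n$ be open sets. Suppose that
\begin{itemize}
\item[(a)] $g_j$ is polynomially bounded outside $S_j$;
\item[(b)] $g_i-g_j$ is transcendental for $i\ne j$, and $g_j-g_0$ has order at most $\mu_j$ for $j\ge1$, where $0<\mu_1\le\dots\le\mu_n<\infty$;
\item[(c)] $\sup_{r>0}\theta(r,\bigcup_jS_j)<2\pi$.
\end{itemize}
Then
\[
\Big\langle\sum_{j=0}^n\theta(\cdot,S_j)-\theta\Big(\cdot,\bigcap_{j=0}^nS_j\Big)\Big\rangle\ge\sum_{j=1}^n\frac\pi{\mu_j}.
\]
\end{theorem}

For $n=1$ the conclusion is the classical estimate $\langle S_0\cup S_1\rangle\ge\pi/\mu_1$. Note that no assumption is made on the growth of the functions $g_j$ themselves, or on their linear independence.

\section{Proof of Theorem~\ref{main}}

Take distinct asymptotic functions $a_0,\dots,a_n$, $n\ge1$, of orders $\sigma_0\le\dots\le\sigma_n<1/2$, and apply Theorem~\ref{wind}. Let $\mathcal G_m$ be a non-empty group, and let $\mathcal G_m'$ be obtained by removing its least element. By part~(c),
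\[
\sum_{j\in\mathcal G_m}\theta(r,S_j)-\theta\Big(r,\bigcap_{j\in\mathcal G_m}S_j\Big)=\frac{2\pi|\mathcal G'_m|+\theta(r^3,Z_m)}3.
\]
If $\mathcal G_m'$ is non-empty, we apply Theorem~\ref{system} with $\mu_j=3\sigma_j+\eps$ and let $\eps\to0$. This gives
\[
\langle Z_m\rangle\ge\sum_{j\in\mathcal G'_m}\Big(\frac\pi{\sigma_j}-2\pi\Big).
\]
The sets $\Omega_m$ and $Z_m$ are disjoint outside a bounded set, so
\[
\frac k\rho+\sum_m\sum_{j\in\mathcal G'_m}\Big(\frac1{\sigma_j}-2\Big)\le2.
\]
At most $k$ indices are missing from the double sum, and one of them is $0$. Hence \eqref{relation} holds for $a_0,\dots,a_n$.

It follows that, for each $\sigma<1/2$, only finitely many asymptotic functions have order at most $\sigma$. Thus those of order less than $1/2$ can be listed with non-decreasing orders, and \eqref{relation} holds for the whole list.\qed

\section{Applications of estimates of Beurling and Tsuji}

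We use the following standard consequence of Tsuji's estimate for harmonic measure; see \cite[Theorem~III.67]{Tsu} or \cite[Section~8.1]{Hay}.

\begin{lemma}\label{tsuji}
There is an absolute constant $C_0$ with the following property. Let $u\ge0$ be continuous for $|z|\le R$ and subharmonic for $|z|<R$, and suppose that $u$ vanishes somewhere on each circle $|z|=t\le R$. Then, for $0<4r\le R$,
\[
\max_{|z|\le r}u\le C_0\exp\Big(-\pi\int_{2r}^{R/2}\frac{dt}{t\,\theta(t,\{u>0\})}\Big)\max_{|z|\le R}u.
\]
\end{lemma}

Since $\theta\le2\pi$, this contains the following form of Beurling's estimate (compare \cite[Lemma~4.1]{NRS}):
\begin{equation}\label{beur}
\max_{|z|\le r}u\le2C_0(r/R)^{1/2}\max_{|z|\le R}u.
\end{equation}

Our first application is an alternative of Phragm\'en--Lindel\"of type.

\begin{lemma}\label{PL}
Let $\Omega$ be an open set whose complement meets every circle centred at $0$. Let $u\ge0$ be continuous and subharmonic in $\C$, with $u(z)\le A(1+|z|)^\tau$ on $\partial\Omega$, where $A>0$ and $0<\tau<1/2$. Let $b(r)$ be the supremum of $u$ on $\Omega\cap\{|z|\le r\}$. Then one of the following holds:
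\begin{itemize}
\item[(i)] $b(r)\le A'r^\tau$ for $r\ge1$, where $A'$ depends only on $A$ and $\tau$;
\item[(ii)] $b(r)/r^\tau\to\infty$, and $\langle\Omega\rangle\ge\pi/\lambda$, where $\lambda=\limsup\log b(r)/\log r$. In particular, $\lambda\ge1/2$.
\end{itemize}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{tsuji} to the function that equals $(u-A(1+R)^\tau)^+$ in $\Omega$ and $0$ elsewhere. For $r\ge1$ and $R\ge4r$, we obtain
\begin{equation}\label{step}
b(r)\le A(2R)^\tau+C_0\exp\Big(-\pi\int_{2r}^{R/2}\frac{dt}{t\,\theta(t,\Omega)}\Big)b(R).
\end{equation}
Choose $L\ge4$ with $8C_0L^{-1/2}\le L^{-\tau}$, and put $A'=2A(2L)^\tau$. If $b(r)>A'r^\tau$ for some $r\ge1$, then \eqref{step} gives $b(Lr)\ge2L^\tau b(r)$. This step can be repeated, so $b(r)/r^\tau\to\infty$.

In that case fix $T\ge2$. For $R=e^Tr$ and $r$ large, the first term on the right of \eqref{step} is at most $b(r)/2$. Multiplying the resulting inequalities over consecutive intervals, we find that
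\[
\pi\int_{E}\frac{dt}{t\,\theta(t,\Omega)}\le\Big(\lambda+\frac{\log 2C_0}T+o(1)\Big)\log R\quad\text{as }R\to\infty,
\]
where $E\subset[1,R]$ has logarithmic measure $(1-T^{-1}\log4+o(1))\log R$. By the Cauchy--Schwarz inequality,
\[
\pi(1-T^{-1}\log4)^2\le(\lambda+T^{-1}\log 2C_0)\langle\Omega\rangle,
\]
provided that $\lambda<\infty$. Now let $T\to\infty$.
\end{proof}

Our second application gives a definite rate of growth on every long interval.

\begin{lemma}\label{grow}
Let $g$ be a transcendental entire function that is polynomially bounded on a set meeting every circle centred at $0$. Then, for each $T\ge2$ and all large $r$,
\[
\log M(r,g)\le4C_0e^{-T/2}\log M(e^Tr,g).
\]
\end{lemma}

\begin{proof}
Apply \eqref{beur} with $R=e^Tr$ to $(\log|g|-K\log R)^+$, for a large constant $K$. Since $\log M(r,g)/\log r\to\infty$, we have $K\log R\le\frac12\log M(r,g)$ for large $r$.
\end{proof}

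\section{Proof of Theorem~\ref{wind}}

In this section a \emph{path} is a simple polygonal path from $0$ to $\infty$ with finitely many segments in each disc. By approximating and removing loops, we can choose paths $\gamma_j$ on which $f-a_j\to0$. Put $u=\log^+|f|$ and fix $\tau$ with $\max_j\sigma_j<\tau<1/2$.

\subsection*{The regions of growth}
We apply Lemma~\ref{PL} to each component of $\C\setminus\bigcup_j\gamma_j$. A component for which (ii) holds satisfies $\langle\Omega\rangle\ge\pi/\rho$, so there are only finitely many of these, say $\Omega_1,\dots,\Omega_k$. Since the constant in (i) is uniform,
\begin{equation}\label{small}
u(z)=O(|z|^\tau)\quad\text{as }z\to\infty\text{ outside }\Omega_1\cup\dots\cup\Omega_k.
\end{equation}
If $k=0$, then each $f-a_j$ has order less than $1/2$ and so vanishes identically, by Wiman's theorem. This is impossible, so $k\ge1$.

Each $\Omega_m$ is unbounded and has a locally finite polygonal boundary. Hence there are paths $\Gamma_1,\dots,\Gamma_k$, meeting only at $0$, such that $\Gamma_m$ eventually lies in $\Omega_m$. These divide the plane into $k$ domains $\Delta_1,\dots,\Delta_k$. Let $\mathcal G_m$ be the set of $j$ such that $\gamma_j$ eventually lies in $\Delta_m$. For $j\in\mathcal G_m$, we alter a bounded part of $\gamma_j$ to obtain a path $\gamma'_j$ in $\Delta_m\cup\{0\}$. This path divides $\C\setminus\Gamma_1$ into two domains, and we let $D_j$ be the one on its clockwise side.

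For distinct $i,j\in\mathcal G_m$, let $Z_{ij}$ be the set of points off $\gamma_i'\cup\gamma'_j$ that lie in exactly one of $D_i$ and $D_j$. This is an open subset of $\Delta_m$ with boundary in $\gamma_i'\cup\gamma'_j$. Let $Z_m$ be the union of these sets.

We claim that $Z_{ij}\cap\Omega_l$ is bounded, for each $l$. A point off the paths lies in $Z_{ij}$ exactly when a generic polygonal arc joining it to $\Gamma_l\setminus\{0\}$ crosses $\gamma_i'$ and $\gamma_j'$ an odd number of times in total. Modulo $2$, the paths $\gamma_j$ and $\gamma_j'$ differ by a bounded cycle. So if both ends of the arc are far from $0$, then this parity is the same for $\gamma_i$ and $\gamma_j$. For a point of $\Omega_l$ the arc can be taken in $\Omega_l$, where it meets neither of these paths. This proves the claim.

Thus the sets $\Omega_m$ and $Z_m$ are disjoint outside a bounded set. By \eqref{small}, alternative (ii) of Lemma~\ref{PL} cannot hold for $Z_{ij}$. Hence
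\begin{equation}\label{lens}
u(z)=O(|z|^{\tau'})\ \text{ in }Z_{ij},\quad\text{whenever }\max\{\sigma_i,\sigma_j\}<\tau'<1/2.
\end{equation}

Next we show that $d=a_j-a_i$ is transcendental for distinct $i,j\in\mathcal G_m$. If $d$ is a polynomial, then $\gamma_i$ and $\gamma_j$ are eventually disjoint. So $Z_{ij}$ coincides, outside a bounded set, with a Jordan domain in the sphere that is bounded by tails of these paths and an arc joining them, and whose closure contains no zero of $d$. The function $(f-a_i)/d$ tends to $0$ along one tail and to $1$ along the other. By \eqref{lens} and \eqref{beur}, it is bounded in the domain. This contradicts Lindel\"of's theorem.

\subsection*{The winding}
Fix a non-empty group $\mathcal G=\mathcal G_m$ and a branch $\psi$ of $z^{1/3}$ in $\C\setminus\Gamma_1$. For $j\in\mathcal G$, the function that equals $e^{2\pi i/3}\psi$ in $D_j$, and $\psi$ on the other side of $\gamma'_j$, extends across $\Gamma_1$ to a branch of $z^{1/3}$ in $\C\setminus\gamma'_j$. Let $S_j$ be its image.

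Apart from curves, each $S_j$ contains exactly one cube root of each point $z$, namely $\psi(z)$ or $e^{2\pi i/3}\psi(z)$. The choice is the same for all $j\in\mathcal G$ exactly when $z\notin Z_m$. This proves part~(c). Also, for $z\in Z_{ij}$, one of these two roots lies in $S_i\setminus S_j$ and the other in $S_j\setminus S_i$.

Put $H_j(w)=f(w^3)-a_j(w^3)$, so that $H_j$ is bounded on $\partial S_j$. We construct an entire function $g_j$ such that
\begin{equation}\label{approx}
g_j-H_j\mathbf 1_{S_j}\ \text{ is polynomially bounded in }\C.
\end{equation}
Take $K_0>\sup_{\partial S_j}|H_j|$ and a smooth function $\chi:[0,\infty)\to[0,1]$ equal to $0$ on $[0,K_0]$ and to $1$ on $[K_0+1,\infty)$. The function $\Phi=H_j\,\chi(|H_j|)\mathbf 1_{S_j}$ is smooth, vanishes near $0$, and differs from $H_j\mathbf 1_{S_j}$ by at most $K_0+1$. Moreover,
\[
|\bar\partial\Phi|\le C|H_j'|/(1+|H_j|^2).
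\]
As $H_j$ has finite order, its Ahlfors--Shimizu characteristic grows at most like a power. So there is $K$ such that, for large $R$,
\[
\iint_{|w|<R}|\bar\partial\Phi|^2\le R^K\quad\text{and}\quad\sup_{|w|<R}|\bar\partial\Phi|\le\exp(R^K).
\]
For an integer $N>K+2$, put
\[
v(w)=\frac1\pi\iint_{\C}\Big(\frac wt\Big)^N\frac{\bar\partial\Phi(t)}{w-t}\,dA(t).
\]
Then $\bar\partial v=\bar\partial\Phi$. For large $w$, the region $|t-w|\ge1$ contributes $O(|w|^N)$ to $v(w)$, and the disc $|t-w|\le\exp(-(2|w|)^K)$ contributes $O(1)$. The remaining annulus contributes $O(|w|^K)$, by the Cauchy--Schwarz inequality. Thus $g_j=\Phi-v$ is entire and satisfies \eqref{approx}, which gives part~(a).

Finally, we prove part~(b). Up to a polynomially bounded term, $g_i-g_j$ equals $d(w^3)$ in $S_i\cap S_j$, equals $H_i$ in $S_i\setminus S_j$, equals $-H_j$ in $S_j\setminus S_i$, and vanishes elsewhere. So the bound on its order follows from \eqref{lens}. If $g_i-g_j$ were a polynomial, then $d$ would be polynomially bounded off $Z_{ij}$, and both $f-a_i$ and $f-a_j$ would be polynomially bounded in $Z_{ij}$. Then $d$ would be a polynomial, which we have excluded.\qed

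\section{Two lemmas on filtrations}

Let $V$ be a finite-dimensional vector space over a field $\F$. A \emph{filtration} on $V$ is a function $\phi:V\to[0,\infty)$ such that
\[
\phi(0)=0,\quad\phi(cv)=\phi(v)\ \text{ for }c\ne0,\quad\phi(v+v')\le\max\{\phi(v),\phi(v')\}.
\]
The sets $\{\phi\le t\}$ are subspaces, and there is a basis that contains a basis of each of them. We call such a basis \emph{adapted}. The values $h_1\ge h_2\ge\cdots$ of $\phi$ on an adapted basis are the \emph{heights} of $V$. Thus the number of heights exceeding $t\ge0$ is the codimension of $\{\phi\le t\}$.

A subspace $U$ inherits a filtration by restriction, and $V/U$ inherits one by taking the minimum over each coset. We use the following facts.
\begin{itemize}
\item The list of heights of $V$ is the union of the lists for $U$ and $V/U$. This follows by counting dimensions.
\item If $\phi$ depends on a parameter, and the functions $\phi(v,\cdot)$ are Lipschitz uniformly in $v$, then the heights of every subquotient are Lipschitz.
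\item If two finite lists of Lipschitz functions agree at each point, apart from order and zero entries, then the sums of the squares of their derivatives agree almost everywhere. Indeed, two Lipschitz functions have equal derivatives almost everywhere on the set where they agree.
\end{itemize}

Next, let $P$ be a partition of $\{0,\dots,n\}$. Its \emph{rank} is $n+1$ minus the number of its classes. We write $P\le P'$ if each class of $P$ lies in a class of $P'$. A chain of partitions is \emph{maximal} if the rank increases by one at each step. Let $V_P\subset\F^{n+1}$ be spanned by the vectors $e_i-e_j$ with $i,j$ in the same class, so $\dim V_P$ is the rank of $P$.

For $A\subset\{0,\dots,n\}$, let $V_A$ be spanned by the vectors $e_i-e_j$ with $i,j\in A$. Then $V_A\cap V_P$ is spanned by those with $i,j\in A$ in the same class of $P$. Let $N(P,A)$ be the number of classes of $P$ that do not meet $A$. Note that $N(P,A)\ge N(P',A)$ when $P\le P'$.

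Our first lemma is a version of Wirtinger's inequality. Its proof uses Gabriel's theorem, which says that a finite sequence of finite-dimensional vector spaces, with a linear map in one direction between each pair of neighbours, is a direct sum of interval modules; see \cite[Section~2]{CdS}.

\begin{lemma}\label{wirt}
Let $P<P'$. Let the circle $\R/2\pi\Z$ be divided into finitely many closed arcs, each carrying a set $A\subset\{0,\dots,n\}$, denoted by $A(y)$ for $y$ in the arc. Suppose that some arc carries the full set. Then there are a maximal chain $P=Q_0<\dots<Q_r=P'$ and numbers $0\le L_1\le\dots\le L_r$ such that
\begin{equation}\label{lengths}
\sum_mL_m\le\int\big(N(P,A(y))-N(P',A(y))\big)\,dy,
\end{equation}
with the following property.

Let $\phi(\cdot,y)$ be filtrations on $V_{P'}$ that are uniformly Lipschitz in $y$ and vanish on $V_A\cap V_{P'}$ throughout each closed arc carrying $A$. Let $q_m(y)$ be the height of $V_{Q_m}/V_{Q_{m-1}}$, and let $p\ge0$ be a non-increasing function on $[0,\infty)$ with $Lp(L)\le\pi$. Then
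\begin{equation}\label{wirtinger}
\int\sum_m(q_m')^2\,dy\ge\int\sum_mp(L_m)^2q_m^2\,dy.
\end{equation}
\end{lemma}

\begin{proof}
Put $V=V_{P'}/V_P$, and cut the circle in the middle of an arc carrying the full set. To each arc attach the subspace $W\subset V^*$ that annihilates the image of $V_A\cap V_{P'}$. To each division point attach the intersection of the spaces on either side. This gives a sequence of subspaces, beginning and ending with $0$, in which neighbours are related by inclusion.

By Gabriel's theorem, there are functionals $\lambda_1,\lambda_2,\dots,\lambda_s\in V^*$ and open intervals $J_1,J_2,\dots,J_s$, ending at division points, such that for each $y$ the $\lambda_\alpha$ with $y\in J_\alpha$ form a basis of the space attached to $y$. We call these indices $\alpha$ \emph{active} at $y$, and we number the intervals so that $|J_1|\ge|J_2|\ge\cdots$.

We first construct the chain. Put $R_0=P'$. Let $i$ and $j$ be in the same class of $R_\alpha$ if they are in the same class of $R_{\alpha-1}$ and $\lambda_\alpha(e_i-e_j)=0$. Refine $P\le R_s\le\dots\le R_0$ to a maximal chain $(Q_m)$. Put $L_m=|J_\alpha|$ for the steps between $R_\alpha$ and $R_{\alpha-1}$, and $L_m=0$ for the steps below $R_s$.

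If $y\in J_\alpha$, then $\lambda_\alpha$ annihilates $V_{A(y)}\cap V_{P'}$. So each class of $R_{\alpha-1}$ contains at most one class of $R_\alpha$ that meets $A(y)$. Hence
\[
N(R_\alpha,A(y))-N(R_{\alpha-1},A(y))
\]
equals the number of steps between these partitions. For other $y$ this difference is non-negative. Integrating and summing over $\alpha$ gives \eqref{lengths}.

Now let $\phi$ also denote the filtration on $V$. For $y\in J_\alpha$, put
\[
t_\alpha(y)=\min\{\phi(v,y):\lambda_\alpha(v)=1,\ \lambda_\beta(v)=0\text{ for all active }\beta<\alpha\},
\]
and put $t_\alpha(y)=0$ for other $y$. The $t_\alpha(y)$ are the heights of the successive quotients in the flag of kernels of the active functionals. Since $\phi(\cdot,y)$ vanishes on their common kernel, the $t_\alpha(y)$ are, apart from zeros, the heights of $V$. The same is true of the $q_m(y)$.

Each $t_\alpha$ is Lipschitz inside each arc, and we check that it is continuous at a division point $y$. The filtration $\phi(\cdot,y)$ vanishes on the common kernel of the functionals active at $y$, because this kernel is the sum of those for the two adjacent arcs. By adding a vector from this kernel to $v$, we can give arbitrary values to the further functionals active on one adjacent arc, without increasing $\phi(v,y)$. So the one-sided limits of $t_\alpha$ equal $t_\alpha(y)$. In particular, $t_\alpha$ tends to $0$ at the ends of $J_\alpha$. By Wirtinger's inequality,
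\begin{equation}\label{bars}
\int\sum_m(q'_m)^2=\int\sum_\alpha(t'_\alpha)^2\ge\int\sum_\alpha p(|J_\alpha|)^2t_\alpha^2.
\end{equation}

Finally, take $L\ge0$, and let $\alpha$ be the number of intervals longer than $L$. The numbers $t_\beta(y)$ with $\beta\le\alpha$ are, apart from zeros, the heights of the quotient of $V$ by the common kernel of the active $\lambda_\beta$ with $\beta\le\alpha$. This kernel contains $V_{R_\alpha}/V_P$, so that quotient is a quotient of $V_{P'}/V_{R_\alpha}$. Hence
\[
\sum_{|J_\beta|>L}t_\beta^2\le\sum_{L_m>L}q_m^2,\quad\text{while}\quad\sum_\beta t_\beta^2=\sum_mq_m^2.
\]
As $p$ is non-increasing, summation by parts gives $\sum p(|J_\beta|)^2t_\beta^2\ge\sum p(L_m)^2q_m^2$. With \eqref{bars}, this proves \eqref{wirtinger}.
\end{proof}

Our second lemma produces filtrations from holomorphic functions. We write $\zeta=x+iy$ for points of the cylinder $\C/2\pi i\Z$. We denote by $\Lim$ the limit along a fixed free ultrafilter on the indices $\nu$, and say that a statement holds for \emph{most} $\nu$ if it holds on a set in this ultrafilter.

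\begin{lemma}\label{limit}
Let $U$ be a finite-dimensional complex normed space. For each $\nu$, let $v\mapsto g^\nu_v$ be a linear map from $U$ to the holomorphic functions on the half-cylinder $x<T$. Suppose that $B_\nu\to\infty$ and that $\log|g_v^\nu|\le2B_\nu$ for $\|v\|\le1$. Let $\eps>0$ and $0<\delta<1/4$, and put $\|g\|_\zeta=\max_{|\eta|\le\delta}|g(\zeta+\eta)|$.

Then there are a field $\F\supset\C$ and filtrations $\phi(\cdot,\zeta)$ on $U\otimes\F$, defined for $x<T-2\delta$, such that
\begin{itemize}
\item[(a)] $\phi(v,\zeta)=\big(\Lim B_\nu^{-1}\log\|g_v^\nu\|_\zeta-\eps\big)^+$ for $v\in U$;
\item[(b)] the functions $\phi(v,\cdot)$, $v\in U\otimes\F$, are uniformly bounded and uniformly Lipschitz;
\item[(c)] if $h_1\ge\dots\ge h_r$ are the heights of a subspace of $U\otimes\F$, then $h_1$ is subharmonic and, in the sense of distributions,
\[
\Delta\sum_ih_i^2\ge2\sum_i|\nabla h_i|^2.
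\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $\K$ be the ultrapower of $\C$, that is, the field of complex sequences, two being identified if they agree for most $\nu$. It is algebraically closed. For $c\in\K$ put $\ell(c)=\Lim B_\nu^{-1}\log|c_\nu|$, and define the ring $\mathcal O=\{\ell\le0\}$ and its ideal $\mathfrak m=\{\ell<0\}$. By Zorn's lemma, there is a maximal subfield $\F$ of $\mathcal O$ containing $\C$. Its non-zero elements satisfy $\ell=0$.

We claim that
\begin{equation}\label{residue}
\mathcal O=\F+\mathfrak m.
\end{equation}
The roots of a monic polynomial over $\F$ lie in $\mathcal O$, and hence in $\F$ by maximality. Let $c\in\mathcal O$. If some monic polynomial over $\F$ maps $c$ into $\mathfrak m$, then $c-\alpha\in\mathfrak m$ for one of its roots $\alpha$. Otherwise $\F(c)\subset\mathcal O$, so $c\in\F$. This proves \eqref{residue}.

Each $v\in U\otimes\mathcal O$ is represented by a sequence $(v_\nu)$ in $U$. We write $g_v^\nu$ for $g^\nu_{v_\nu}$ and put
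\[
\ell(v,\zeta)=\Lim B_\nu^{-1}\log\|g^\nu_v\|_\zeta\le2.
\]
Then $\ell(cv,\zeta)=\ell(c)+\ell(v,\zeta)$, and $\ell(v+v',\zeta)\le\max\{\ell(v,\zeta),\ell(v',\zeta)\}$, with equality when these two numbers differ. So $\phi(v,\zeta)=(\ell(v,\zeta)-\eps)^+$ is a filtration on $U\otimes\F$ satisfying~(a).

For most $\nu$, the subharmonic function $B_\nu^{-1}\log^+|g_v^\nu|$ takes values in $[0,3]$. The three circles theorem, with radii $\delta$, $\delta+|\zeta-\zeta'|$ and $2\delta$, then shows that $B_\nu^{-1}\log^+\|g^\nu_v\|_\zeta$ is Lipschitz with constant $5/\delta$. This gives~(b).

The main step is to prove that the sum $H_W$ of the heights of a subspace $W$ is subharmonic. It is continuous, so we need only check the sub-mean inequality on small circles about a point $\zeta_0$. Group a basis adapted at $\zeta_0$ according to the values of $\phi$. This splits $W$ into summands, on each of which $\phi(\cdot,\zeta_0)$ is constant away from $0$. By~(b), the values on different summands remain separated near $\zeta_0$, so $H_W$ is there the sum of the corresponding functions for the summands. We may therefore assume that $\phi(v,\zeta_0)=t$ for all non-zero $v\in W$. We may also assume that $t>0$, since $H_W\ge0$.

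Take a basis $v^1,\dots,v^r$ of $W$, and consider the subharmonic functions
\[
d_\nu(\zeta)=B_\nu^{-1}\log\max_{|\eta_1|,\dots,|\eta_r|\le\delta}\big|\det\big(g^\nu_{v^i}(\zeta+\eta_j)\big)_{i,j}\big|.
\]
A change of basis over $\F$ alters $d_\nu$ by a constant whose limit is $0$. Using a basis adapted at $\zeta$, and expanding the determinant, we see that $\Lim d_\nu(\zeta)\le H_W(\zeta)+r\eps$. The majorants used here are uniformly Lipschitz. So, by compactness, for each $\eps'>0$ and each small circle about $\zeta_0$,
\begin{equation}\label{upper}
d_\nu\le H_W+r\eps+\eps'\quad\text{on this circle, for most }\nu.
\end{equation}

For a lower bound, let $c_1,\dots,c_r$ be sequences with $\max_i|c_{i,\nu}|=1$. By \eqref{residue}, the vector $c=(c_i)$ is the sum of a non-zero vector in $\F^r$ and a vector in $\mathfrak m^r$. Hence
\begin{equation}\label{unit}
\ell\Big(\sum_ic_iv^i,\zeta_0\Big)=t+\eps.
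\end{equation}
For each $\nu$, choose successively combinations $G_1,\dots,G_r$ of the functions $g^\nu_{v^i}$, each with largest coefficient of modulus $1$, and points $\eta_1,\dots,\eta_r$ with $|\eta_j|\le\delta$, such that
\[
G_j(\zeta_0+\eta_i)=0\ \text{ for }i<j,\quad\text{and}\quad|G_j(\zeta_0+\eta_j)|=\|G_j\|_{\zeta_0}.
\]
The matrix $(G_j(\zeta_0+\eta_i))$ is triangular, and the matrix of coefficients has determinant at most $r!$ in modulus. So \eqref{unit} gives
\[
\Lim d_\nu(\zeta_0)\ge r(t+\eps)=H_W(\zeta_0)+r\eps.
\]
Together with \eqref{upper}, this proves the sub-mean inequality for $H_W$.

Now let $h_1\ge\dots\ge h_r$ be the heights of a subspace. The continuous function $h_1+\dots+h_j$ is the maximum of $H_W$ over its $j$-dimensional subspaces $W$, so it is subharmonic. Thus each $h_i$ is Lipschitz and $\Delta h_i$ is a signed measure. With $h_{r+1}=0$, we obtain
\[
\tfrac12\Delta\sum_ih_i^2-\sum_i|\nabla h_i|^2=\sum_ih_i\Delta h_i=\sum_j(h_j-h_{j+1})\Delta(h_1+\dots+h_j)\ge0,
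\]
which proves~(c).
\end{proof}

\section{Proof of Theorem~\ref{system}}

For $\zeta$ in the cylinder, put $A(\zeta)=\{j:e^\zeta\notin S_j\}$, and let
\[
\omega(x)=\sum_j\theta(e^x,S_j)-\theta\Big(e^x,\bigcap_jS_j\Big).
\]
Put $m_{ij}(x)=\log M(e^x,g_i-g_j)$, so that $m_{ij}(x)/x\to\infty$ for $i\ne j$. For a partition $P$ of positive rank, let $s(P,x)$ be the largest $m_{ij}(x)$ with $i\ne j$ in the same class. For $1\le k\le n$ and large $x$, put
\[
s_k(x)=\min\{s(P,x):P\text{ has rank }k\}\quad\text{and}\quad\Lambda(x)=\sum_{k=1}^n\mu_k^{-2}\log s_k(x).
\]
Note that $s_k(x)$ is non-decreasing in both $k$ and $x$. Using the partition whose only non-trivial class is $\{0,\dots,k\}$, we see that $\log s_k(x)\le(\mu_k+o(1))x$. Hence
\begin{equation}\label{Lupper}
\Lambda(x)\le\Big(\sum_k\frac1{\mu_k}+o(1)\Big)x.
\end{equation}

We shall prove the following lower bound for the growth of $\Lambda$.

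\begin{lemma}\label{window}
Let $\beta>1$ and $\kappa=(\log\beta)/(\beta-1)$. There is a constant $C$, depending only on $n$, $\beta$ and the $\mu_k$, such that for each $T>3$
\[
\liminf_{x\to\infty}\Big(\Lambda(x+T)-\Lambda(x)-\kappa\int_x^{x+T}\Big(\sum_k\frac2{\mu_k}-\frac{\omega(t)}\pi\Big)dt\Big)\ge-C.
\]
\end{lemma}

This lemma implies Theorem~\ref{system}. Indeed, let $\omega_*=\liminf X^{-1}\int_0^X\omega$. Adding the inequalities for consecutive intervals of length $T$, and using \eqref{Lupper}, we obtain
\[
\sum_k\frac1{\mu_k}\ge\kappa\Big(\sum_k\frac2{\mu_k}-\frac{\omega_*}\pi\Big)-\frac CT.
\]
Letting $T\to\infty$ and then $\beta\to1$ gives $\omega_*\ge\sum_k\pi/\mu_k$, as required.

\begin{proof}[Proof of Lemma~\ref{window}]
Throughout, $C$ and $c$ denote positive constants that depend only on $n$, $\beta$ and the $\mu_k$. Let $x_\nu\to\infty$ be a sequence along which the lower limit is attained. We pass to subsequences freely. The integral is bounded, so we may assume that $\Lambda(x_\nu+T)-\Lambda(x_\nu)$ is bounded. Then each ratio $s_k(x_\nu+T)/s_k(x_\nu)$ is bounded.

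\smallskip\noindent{\it Step 1: separation of scales.}
Start from the partition $P_0$ into single points. Obtain $P_k$ from $P_{k-1}$ by merging the classes of a pair $i,j$, in different classes, for which $m_{ij}(x_\nu+T)$ is least. Any partition of rank $k$ joins some pair that $P_{k-1}$ separates, so this least value is at most $s_k(x_\nu+T)$. By the triangle inequality,
\begin{equation}\label{kruskal}
s(P_k,x_\nu+T)\le s_k(x_\nu+T)+\log n.
\end{equation}
We may assume that the chain $(P_k)$ does not depend on $\nu$, and that each ratio $s_{k+1}(x_\nu+T)/s_k(x_\nu+T)$ has a limit in $[1,\infty]$. Break $\{1,\dots,n\}$ into runs of consecutive indices at the places where this limit is infinite.

Consider one run, $a<k\le a'$. In the rest of the proof, sums over $k$ are taken over this run. Put
\[
B_\nu=s_{a'}(x_\nu+T),\qquad d(A)=N(P_a,A)-N(P_{a'},A)\ge0,
\]
and, for $x\le T$,
\[
\bar s(P,x)=\Lim\frac{s(P,x_\nu+x)}{B_\nu},\qquad\bar s_k(x)=\Lim\frac{s_k(x_\nu+x)}{B_\nu}.
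\]
For $k$ in the run, $0<\bar s_k(0)\le\bar s_k(T)=\bar s(P_k,T)\le1$. If $a\ge1$, then $\bar s(P_a,T)=0$. We shall prove that
\begin{equation}\label{run}
\sum_k\mu_k^{-2}\log\frac{\bar s_k(T)}{\bar s_k(0)}\ge\kappa\Big(T\sum_k\frac2{\mu_k}-\frac{\mathcal D}\pi\Big)-C,
\end{equation}
where
\[
\mathcal D=\Lim\iint_{0\le x\le T}d(A(x_\nu+\zeta))\,dx\,dy.
\]
The sum of $d(A)$ over all the runs is $N(P_0,A)-N(P_n,A)$, and the integral of this over a circle is $\omega$. So the lemma follows by adding \eqref{run} over the runs.

\smallskip\noindent{\it Step 2: the energies.}
Let $U$ be the complex space $V_{P_{a'}}$, and put
\[
g^\nu_v(\zeta)=\sum_jv_jg_j(e^{x_\nu+\zeta}),\quad\text{for }v\in U.
\]
By \eqref{kruskal}, Lemma~\ref{limit} applies. We take $\eps=\bar s_{a+1}(0)/2$ and a small $\delta$, which will later tend to $0$. From now on the spaces $V_P$ and $V_A$ are taken over $\F$. Note that $\phi$ vanishes on $V_{P_a}$.

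For $P_a\le P\le P_{a'}$, let $h_1\ge h_2\ge\cdots$ be the heights of $V_P$, and put
\[
I_P(x)=\frac12\int\sum_ih_i^2\,dy,\qquad E_P(x)=\int\sum_i|\nabla h_i|^2\,dy.
\]
By Lemma~\ref{limit}, $I_P''\ge E_P$ as distributions. So $I_P$ is convex, and its right derivative $D_P$ is non-decreasing, with $D_P'\ge E_P$ almost everywhere. We have $D_{P_a}=0$, and we claim that, for $P>P_a$,
\begin{equation}\label{ends}
D_P(1)\ge c\,\bar s(P,0)^2\quad\text{and}\quad D_P(T-2)\le\pi n\,\bar s(P,T)^2.
\end{equation}

Since $V_P$ is spanned by vectors $e_i-e_j$, we have $I_P(x)\le\pi n\,\bar s(P,x+1)^2$ for $x\le T-1$. By convexity, this gives the second inequality. Next, $h_1$ is bounded and subharmonic, and its maximum on the circle $x=0$ is at least $\bar s(P,0)-\eps\ge\bar s(P,0)/2$. By Poisson's inequality in the variable $e^\zeta$, its mean on the circle $x=1$ is at least $\bar s(P,0)/6$. Hence $I_P(1)\ge\bar s(P,0)^2/12$. On the other hand, Lemma~\ref{grow} gives $T_0$, depending only on $n$, such that
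\[
I_P(-T_0-1)\le\pi n\,\bar s(P,-T_0)^2\le\bar s(P,0)^2/24.
\]
The first inequality in \eqref{ends} now follows by convexity.

\smallskip\noindent{\it Step 3: where the filtration vanishes.}
We use the standard compactness theorem for subharmonic functions and Hartogs' lemma \cite[Theorem~4.1.9]{Hor}. For $i,j$ in the same class of $P_{a'}$, we may assume from the outset that $B_\nu^{-1}\log^+|g^\nu_{e_i-e_j}|$ converges in $L^1_{\rm loc}$, for $x<T$, to a subharmonic function $u_{ij}$. For $A\subset\{0,\dots,n\}$, let $O_A$ be the open set on which $u_{ij}<\eps$ for all such pairs $i,j\in A$.

Divide the part $1\le x\le T-2$ of the cylinder into a grid of closed rectangles of diameter less than $\delta$. For each rectangle, consider the sets $A$ for which its closed $\delta$-neighbourhood lies in $O_A$; the empty set is always one of them. Choose one that minimises $d(A)$, taking the full set if possible, and call it $A_\delta(\zeta)$ for $\zeta$ in the rectangle. By Hartogs' lemma, $\phi$ vanishes on $V_{A_\delta}\cap V_{P_{a'}}$ throughout the rectangle. Call a column of the grid \emph{good} if one of its rectangles carries the full set.

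We claim that
\begin{equation}\label{grid}
\limsup_{\delta\to0}\iint d(A_\delta)\le\mathcal D,
\end{equation}
and that the total width of the other columns tends to $0$ as $\delta\to0$.

By hypothesis~(a), for $i,j\in A(x_\nu+\zeta)$ we have $\log^+|g^\nu_{e_i-e_j}(\zeta)|=O(x_\nu)=o(B_\nu)$. Hence the area of the set of $\zeta$ with $1\le x\le T-2$ and $\zeta\notin O_{A(x_\nu+\zeta)}$ tends to $0$. So the function $d_*(\zeta)=\min\{d(A):\zeta\in O_A\}$ has integral at most $\mathcal D$ over this part of the cylinder. The sets $O_A$ are open, so $\limsup_{\delta\to0}d(A_\delta(\zeta))\le d_*(\zeta)$, and \eqref{grid} follows.

By hypothesis~(c), the set $A(x_\nu+\zeta)$ is the full set on a fixed proportion of every circle. So, by the same area estimate, the circle $\re\zeta=x$ meets $O_{\{0,\dots,n\}}$ for almost every $x\in[1,T-2]$. Each such $x$ lies in a good column when $\delta$ is small, which proves the second claim.

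\smallskip\noindent{\it Step 4: weighted chains.}
A \emph{weighted chain} is a maximal chain $P_a=Q_a<\dots<Q_{a'}=P_{a'}$, together with integer powers of $\beta$,
\[
c_{a+1}\ge\dots\ge c_{a'}.
\]
With $c_{a'+1}=0$, we associate with it the non-decreasing function
\begin{align*}
G(x)&=\sum_k(c_k-c_{k+1})D_{Q_k}(x)-\sum_k\mu_k^{-2}\log c_k\\
&=\sum_kc_k\big(D_{Q_k}(x)-D_{Q_{k-1}}(x)\big)-\sum_k\mu_k^{-2}\log c_k.
\end{align*}
Let $G_*(x)$ be the infimum of $G(x)$ over all weighted chains. We first show that
\begin{equation}\label{Gends}
G_*(1)\ge2\sum_k\mu_k^{-2}\log\bar s_k(0)-C,\qquad G_*(T-2)\le2\sum_k\mu_k^{-2}\log\bar s_k(T)+C.
\end{equation}

Given $k$, let $k'$ be the last index with $c_{k'}=c_k$. By \eqref{ends},
\[
(c_{k'}-c_{k'+1})D_{Q_{k'}}(1)\ge c\,c_k\bar s_k(0)^2.
\]
Averaging over $k$, we get $G(1)\ge\sum_k\big(c\,c_k\bar s_k(0)^2-\mu_k^{-2}\log c_k\big)$, with a smaller constant $c$. Minimising each term gives the first inequality. For the second, use \eqref{ends} with $Q_k=P_k$ and $1\le c_k\bar s_k(T)^2<\beta$.

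Now fix a weighted chain and a good column. The function $G$ is unchanged if we alter the chain inside a block of equal weights, keeping the ends of the block fixed. In each block we use the chain given by Lemma~\ref{wirt}, for the sets $A_\delta$ in this column. This gives numbers $L_k$, non-decreasing in each block, with
\[
\sum_kL_k\le\int d(A_\delta)\,dy.
\]
Put $p_k=\min\{\pi/L_k,2\mu_n\}$. Then $p_k\ge2\mu_k-\mu_k^2L_k/\pi$, so
\begin{equation}\label{psi}
\sum_k\mu_k^{-2}p_k\ge\Psi(x):=\sum_k\frac2{\mu_k}-\frac1\pi\int d(A_\delta)\,dy.
\end{equation}

Let $q_k$ be the height of $V_{Q_k}/V_{Q_{k-1}}$. For almost every $x$,
\[
D_{Q_k}-D_{Q_{k-1}}=\int q_k\,\partial_xq_k\,dy\quad\text{and}\quad E_{Q_k}-E_{Q_{k-1}}=\int|\nabla q_k|^2\,dy.
\]
Applying \eqref{wirtinger} in each block, we find that, almost everywhere in the column,
\begin{align}
G'&\ge\sum_k(c_k-c_{k+1})E_{Q_k}=\sum_kc_k\int|\nabla q_k|^2\,dy\notag\\
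&\ge\sum_kc_k\int\big((\partial_xq_k)^2+p_k^2q_k^2\big)\,dy\ge2\sum_kp_kc_k\big(D_{Q_k}-D_{Q_{k-1}}\big).\label{carleman}
\end{align}

For $0<t<2\mu_n$, multiply by $\beta$ those weights $c_k$ for which $p_k>t$. The new weights are still non-increasing, because $p_k$ is non-increasing in each block and the weights of different blocks differ by a factor of at least $\beta$. Let $G^t$ be the function associated with the new weighted chain. Then
\[
\int_0^{2\mu_n}(G^t-G)\,dt=(\beta-1)\sum_kp_kc_k\big(D_{Q_k}-D_{Q_{k-1}}\big)-\log\beta\sum_k\mu_k^{-2}p_k.
\]
Since $G^t\ge G_*$, it follows from \eqref{psi} and \eqref{carleman} that
\begin{equation}\label{ode}
G'\ge R(G_*-G)+2\kappa\Psi,\quad\text{where }R=\frac{4\mu_n}{\beta-1}.
\end{equation}
In the columns that are not good we put $\Psi=0$, and then \eqref{ode} holds trivially.

\smallskip\noindent{\it Step 5: integration.}
Since $G$ is non-decreasing, \eqref{ode} implies that, for $1\le x\le T-2$,
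\[
e^{Rx}G(x)\ge e^RG_*(1)+\int_1^xe^{Rt}\big(RG_*(t)+2\kappa\Psi(t)\big)\,dt.
\]
The right side, $Y(x)$ say, does not depend on the weighted chain, so $e^{Rx}G_*(x)\ge Y(x)$. Hence $(e^{-Rx}Y)'\ge2\kappa\Psi$ almost everywhere, and
\[
G_*(T-2)-G_*(1)\ge2\kappa\int_1^{T-2}\Psi(t)\,dt.
\]
We combine this with \eqref{Gends}, whose constants do not depend on $\delta$ or $T$, and let $\delta\to0$. By Step~3 we obtain \eqref{run}, and the proof is complete.
\end{proof}

\section{Proof of Theorem~\ref{sharp}}

For $\sigma>0$, the Mittag-Leffler function $E_\sigma(z)=\sum_{m\ge0}z^m/\Gamma(m/\sigma+2)$ is entire of order $\sigma$. Put
\[
F_\sigma(r,y)=\sigma e^t/t,\quad\text{where }t=r^\sigma e^{i\sigma y},\ y\in\R.
\]
Note that $|F_\sigma(r,y)|\le\sigma r^{-\sigma}$ when $\pi/2\le\sigma|y|\le3\pi/2$. So the classical asymptotic expansion \cite[Section~4.4]{GKMR} shows that, uniformly in $y$ as $r\to\infty$,
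\begin{equation}\label{ML}
E_\sigma(re^{iy})=\sum_{l\in\Z,\ |y+2\pi l|<\pi/(2\sigma)}F_\sigma(r,y+2\pi l)+o(1).
\end{equation}

Let $k\ge1$ be such that the minimum in \eqref{relation} equals $1/\rho$ exactly for $1\le j<k$. Define angles by $y_0=\pi/(2\rho)$ and
\[
y_j=y_{j-1}+\pi\min\{1/\rho,1/\sigma_j-2\},\quad\text{for }j\ge1.
\]
By \eqref{relation}, all of them are at most $2\pi-\pi/(2\rho)$. We construct $f$ so that $f-a_j\to0$ on the ray $\arg z=y_j$. Let $a_0,\dots,a_{k-1}$ be any distinct entire functions of orders $\sigma_0,\dots,\sigma_{k-1}$.

For $j\ge k$ and $z=re^{iy}$, $0\le y\le2\pi$, put
\[
F_j(z)=F_{\sigma_j}(r,y-\vartheta_j)\quad\text{and}\quad b_j(z)=E_{\sigma_j}(ze^{-i\vartheta_j}),
\]
where $\vartheta_j=y_{j-1}+\pi/(2\sigma_j)$. Here $1/4<\sigma_j<1/2$. For $y\le y_{j-1}$ and $r\ge1$, we have $|F_j(z)|\le r^{-1/4}$. The terms of \eqref{ML} that contribute to $b_j$ are those with $y_{j-1}<y+2\pi l<y_j+2\pi$. For $y\ge y_j$ this means that $l=0$, so $F_j-b_j\to0$ there.

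Put $a_j=a_{j-1}+c_jb_j$, for $j\ge k$, where $0<c_j<2^{-j}$. By avoiding finitely many values of $c_j$, we ensure that $a_j$ has order exactly $\sigma_j$ and differs from the earlier functions.

Now cut the plane along the rays $\arg z=\psi_j:=j\pi/\rho$, $0\le j<k$. Define $\Phi=a_j$ in the sector $\psi_j<\arg z<\psi_{j+1}$, for $j<k-1$, and
\[
\Phi=a_{k-1}+\sum_{j\ge k}c_jF_j\quad\text{in the sector }\psi_{k-1}<\arg z<2\pi.
\]
Then $\Phi$ is holomorphic off the cuts and $\log^+|\Phi(z)|=O(|z|^{1/2})$ for $|z|\ge1$. By the estimates above, $\Phi-a_j\to0$ on the ray $\arg z=y_j$, for every $j$.

It remains to remove the cuts. Let $\chi$ be a smooth bounded function with bounded gradient, equal to $0$ within distance $1$ of the cuts and to $1$ beyond distance $2$. Put $G_j(z)=E_\rho(ze^{-i\psi_j})$, for $0\le j<k$. By \eqref{ML}, we have $|G_j(z)|\ge\exp(|z|^\rho/2)$ for large $z$ within distance $2$ of the $j$th cut. Also, $G_j\to0$ on each ray $\arg z=y_i$, since these rays make an angle of at least $\pi/(2\rho)$ with every cut.

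As $\rho>1/2$, we can write $\Phi\,\bar\partial\chi=h+\sum_{j<k}G_jh_j$, where $h$ is smooth with compact support and each $h_j$ is smooth, bounded and integrable. The function
\[
f=\chi\Phi-h*\frac1{\pi z}-\sum_{j<k}G_j\cdot\Big(h_j*\frac1{\pi z}\Big)
\]
satisfies $\bar\partial f=0$, so it is entire. The convolutions are bounded, and the first of them tends to $0$ at $\infty$. Hence $f$ has order at most $\rho$, and $f-a_j\to0$ on the ray $\arg z=y_j$, for every $j$. If the order of $f$ is less than $\rho$, then we replace $f$ by $f+G_0$.\qed

\begin{thebibliography}{99}

\bibitem{Car} T. Carleman, Sur une in\'egalit\'e diff\'erentielle dans la th\'eorie des fonctions analytiques, \emph{C. R. Acad. Sci. Paris} 196 (1933), 995--997.

\bibitem{CdS} G. Carlsson and V. de Silva, Zigzag persistence, \emph{Found. Comput. Math.} 10 (2010), 367--405.

\bibitem{CZ} Y. Chen and Z. Zhang, Explicit folded Reed--Solomon and multiplicity codes achieve relaxed generalized Singleton bounds, \emph{Proc. 57th ACM Symposium on Theory of Computing}, 2025.

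\bibitem{Den} A. Denjoy, Sur les fonctions enti\`eres de genre fini, \emph{C. R. Acad. Sci. Paris} 145 (1907), 106--109.

\bibitem{ES} A. E. Eremenko and M. L. Sodin, The value distribution of meromorphic functions and meromorphic curves from the point of view of potential theory, \emph{St. Petersburg Math. J.} 3 (1992), 109--136.

\bibitem{Fen} P. C. Fenton, Entire functions having asymptotic functions, \emph{Bull. Austral. Math. Soc.} 27 (1983), 321--328.

\bibitem{GKMR} R. Gorenflo, A. A. Kilbas, F. Mainardi and S. V. Rogosin, \emph{Mittag-Leffler functions, related topics and applications}, Springer, 2014.

\bibitem{Hay} W. K. Hayman, \emph{Subharmonic functions, Volume 2}, Academic Press, 1989.

\bibitem{HL} W. K. Hayman and E. F. Lingham, \emph{Research problems in function theory}, Springer, 2019; arXiv:1809.07200.

\bibitem{HMR} A. Hinkkanen, J. Miles and J. Rossi, Asymptotic functions of entire functions, \emph{Comput. Methods Funct. Theory} 21 (2021); arXiv:2102.11332.

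\bibitem{HR} A. Hinkkanen and J. Rossi, Entire functions with asymptotic functions, \emph{Math. Scand.} 77 (1995), 153--160.

\bibitem{Hor} L. H\"ormander, \emph{The analysis of linear partial differential operators I}, Springer, 1983.

\bibitem{NRS} D. A. Nicks, P. J. Rippon and G. M. Stallard, Baker's conjecture for functions with real zeros, \emph{Proc. London Math. Soc.} (3) 117 (2018), 100--124.

\bibitem{Par} A. Parreau, Compactification d'espaces de repr\'esentations de groupes de type fini, \emph{Math. Z.} 272 (2012), 51--86.

\bibitem{ST} C. Shangguan and I. Tamo, Generalized Singleton bound and list-decoding Reed--Solomon codes beyond the Johnson radius, \emph{SIAM J. Comput.} 52 (2023), 684--717.

\bibitem{Tsu} M. Tsuji, \emph{Potential theory in modern function theory}, Maruzen, 1959.

\end{thebibliography}

\end{document}
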